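\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\VE}{\varepsilon}

\begin{document}
\title{Near power savings for polynomial configurations in difference sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\dots,P_\ell$ be integer polynomials of degree at most $k$ that vanish at $0$. We show that if $A\subseteq[1,N]$ and there is no $d\geq1$ for which $A-A$ contains all of $P_1(d),\dots,P_\ell(d)$, then
\[|A|\leq CN^{1-c/(\ell(\log\log N)^2)}.\]
This replaces the logarithmic saving of Lyall and Magyar, and is sharp apart from the factor $(\log\log N)^2$ and the constants. It follows from a bound of the same shape for subsets of $\Z^k$ with no difference on the moment curve.
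\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Furstenberg \cite{F} and S\'ark\"ozy \cite{S} showed that a subset of $[1,N]=\{1,\dots,N\}$ in which no two elements differ by a nonzero square has density $o(1)$. After the work of Pintz, Steiger and Szemer\'edi \cite{PSS} and of Bloom and Maynard \cite{BM}, the bound was brought down to $\exp(-c\sqrt{\log N})$ by Green and Sawhney \cite{GS}. Adajar et al.\ \cite{Ad} extended their method to all intersective polynomials. Recent preprints give a power saving; see also \cite{FLMMR} for cubes.

\begin{thmA}[OpenAI \cite{O1,O2}]
Let $P$ be an intersective polynomial of degree $k\geq2$ with positive leading coefficient. If $A\subseteq[1,N]$ and $A-A$ contains no nonzero value $P(d)$ with $d\geq1$, then $|A|\leq C_PN^{1-c_k}$, where $c_k>0$.
\end{thmA}

Much less is known when several polynomials must lie in $A-A$ at the same argument.

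\begin{thmB}[Lyall and Magyar \cite{LM}]
Let $P_1,\dots,P_\ell\in\Z[d]$ vanish at $0$ and have maximal degree $k\geq2$. If $A\subseteq[1,N]$ and $\{P_1(d),\dots,P_\ell(d)\}\nsubseteq A-A$ for all $d\neq0$, then
\[\frac{|A|}N\leq C(P_1,\dots,P_\ell)\left(\frac{\log\log N}{\log N}\right)^{1/\ell(k-1)}.\]
\end{thmB}

If the $P_i$ are all proportional, then Theorem A and a lifting argument give a power saving. For general families we know of no improvement on Theorem B. The proof of Theorem A prescribes polynomial differences modulo $p$ along graphs with many four-cycles, using the fact that the values of a polynomial fill a positive proportion of $\mathbb F_p$. The points $(d,d^2)$ form a Sidon set in $\mathbb F_p^2$, and we do not see how to adapt that proof to them. We use nothing from it.

\subsection{Statement of Main Results}
Fix $k\geq2$. The letters $c,C$, and all implied constants, denote positive quantities that depend only on $k$ and may change from line to line.

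\begin{thm}\label{T1}
Let $N\geq16$, and let $P_1,\dots,P_\ell\in\Z[d]$ vanish at $0$, have degree at most $k$, and have coefficients of size at most $N^{1/2}$. If $A\subseteq[1,N]$ and $\{P_1(d),\dots,P_\ell(d)\}\nsubseteq A-A$ for all $d\geq1$, then
\[\frac{|A|}N\leq C\exp\left(-\frac c\ell\cdot\frac{\log N}{(\log\log N)^2}\right).\]
\end{thm}

No bound better than $N^{-1/\ell}$ holds in general. Take $P_i(d)=2^id^k$ with $\ell\geq2$, and let $A$ consist of the integers whose binary digits vanish in all positions divisible by $\ell$. Then $|A|\geq cN^{1-1/\ell}$ for large $N$. No nonzero element of $A-A$ has $2$-adic valuation divisible by $\ell$, whereas one of the $P_i(d)$ always does. The natural conjecture is that Theorem \ref{T1} holds without the factor $(\log\log N)^2$. We have not been able to prove this.

The deduction of the following corollary is the one in \cite{LM}.

\begin{cor}
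Let $N$ and the $P_i$ be as in Theorem \ref{T1}. If $A,B\subseteq[1,N]$ and $A+B$ contains no set $m+\{P_1(d),\dots,P_\ell(d)\}$ with $m\in[2,2N]$ and $d\geq1$, then $|A||B|/N^2$ obeys the bound of Theorem \ref{T1}.
\end{cor}

\begin{proof}
For some $m$ the set $D=B\cap(m-A)$ has at least $|A||B|/2N$ elements, and $D-D\subseteq A+B-m$. Apply Theorem \ref{T1} to $D$.
\end{proof}

Write $\gamma(d)=(d,d^2,\dots,d^k)$. Call a subset of $\Z^k$ \emph{free} if no two of its elements differ by $\gamma(d)$ with $d\geq1$. Theorem \ref{T1} will follow from the next result, for which \cite{LM} gives the bound $C(\log\log N/\log N)^{1/(k-1)}$.

\begin{thm}\label{T3}
If $N\geq16$ and $B\subseteq[1,N]^k$ is free, then
\[\frac{|B|}{N^k}\leq C\exp\left(-c\,\frac{\log N}{(\log\log N)^2}\right).\]
\end{thm}

In the usual density increment, Fourier mass at rationals $a/p$ must be removed by passing to progressions. Here most of it is left in place. We maximise a functional that rewards both density and uneven distribution modulo individual primes. The maximiser turns out to be close to the product of its own marginals. We then reweight the curve modulo each prime to fit those marginals, and apply the circle method once.

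Several ingredients have precedents. The lifting and the $L^2$ estimate in Section \ref{main} follow \cite{LM}. Lemma \ref{moment} and the bootstrap over restrictions in Section \ref{energyproof} are modelled on global hypercontractivity \cite{KLLM,KLM}, which was brought into this subject in \cite{GS}. Property (R3) below is a relative of entropic independence \cite{AJKPV} and of the measure decompositions in \cite{El}. Claim \ref{chang} is a form of Chang's lemma \cite{Ch}, and the reweighting is essentially one step of Sinkhorn's matrix scaling \cite{Si}.

\section{Reduction to two key propositions}

\subsection{Proof that Theorem \ref{T3} implies Theorem \ref{T1}}
We may assume that $N$ is large in terms of $k$. Let $\mathcal P$ be the integer matrix with $\mathcal P\gamma(d)=(P_1(d),\dots,P_\ell(d))$, and let $N'=\lfloor N^{1/2}/k\rfloor$. For $m\in\Z^\ell$ the set
\[B_m=\{b\in[1,N']^k:\mathcal Pb+m\in A^\ell\}\]
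is free, and it is empty unless $m\in[1-N,2N]^\ell$. Since $\sum_m|B_m|=(N')^k|A|^\ell$, some $B_m$ has density at least $(|A|/3N)^\ell$. Apply Theorem \ref{T3} and take $\ell$th roots.\qed

\subsection{Regular measures}
Put $Q_M=[1,M]\times\dots\times[1,M^k]$ and $\kappa=k(k+1)/2$, so that $|Q_M|=M^\kappa$. Let $K$ be sufficiently large in terms of $k$; the constants $c,C$ in the proofs of the two propositions below do not depend on $K$. Let $M_0$ be sufficiently large in terms of $K$. The notation $o(\cdot)$ refers to $M_0\to\infty$. Set $\VE=1/200$ and
\begin{gather*}
L=\log M_0,\quad s=8k^2\lceil\log L\rceil,\quad \sigma=K^{-3}s^{-2},\quad \tau=(k+3)\sigma,\quad \Delta=\sigma L/4,\\
p_1=(800Ks)^2,\qquad p_2=L^2s^{-3},\qquad X=\exp(Ls^{-5/4}).
\end{gather*}

A prime $p$ is \emph{middle} if $p_1<p\leq p_2$, and \emph{large} if $p>p_2$. The letters $S,T,U,V$ denote finite sets of primes exceeding $p_1$. A subscript $S$ on a quantity indexed by primes denotes the product over $p\in S$. Put $n_p=p^{2k}$ and $\Omega_p=(\Z/n_p\Z)^k$. Functions on $\Omega_S$ are also viewed as periodic functions on $\Z^k$, and their averages $\E$, norms and inner products refer to the uniform probability measure. Note that $\log p_2\asymp s$, and that for middle $p$
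\begin{equation}\label{sizes}
|\Omega_p|\leq e^{s/2},\qquad n_p^{1/s}\leq2,\qquad n_p^{\tau}=1+o(1).
\end{equation}

For a finitely supported nonnegative measure $\nu$ on $\Z^k$, write $|\nu|$ for its mass, and put $\nu_p(b)=|\Omega_p|\,\nu\{x\equiv b\}$ for $b\in\Omega_p$. For $u,w\geq0$ define
\[h(u)=\int_1^u\log\frac{1+v}2\,dv,\qquad D(u,w)=h(u)-h(w)-h'(w)(u-w).\]
Then $h$ is convex and nonnegative, and $D(u,w)=(1+u)\log\frac{1+u}{1+w}-(u-w)\geq0$.

Let $\mu$ be a probability measure on $Q_M$. Put $m_p=\mu_p$ for middle $p$, and $m_p=1$ for large $p$. The quantity
\[\mathcal D_n(\nu)=|\nu|\sum_{p\text{ middle},\ p\nmid n}\E\,D\bigl(\nu_p/|\nu|,\,m_p\bigr),\qquad \mathcal D_n(0)=0,\]
measures how far the marginals of $\nu$ are from those of $\mu$. It is homogeneous and subadditive in $\nu$, and \eqref{sizes} gives $\mathcal D_n(\nu)\leq p_2^2|\nu|$.

A \emph{piece} with modulus $n$ is a set
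\[E=\{x\in x_0+Q_{M'}:x\equiv a\bmod n\},\qquad x_0,a\in\Z^k,\quad 1\leq M'\leq M,\]
taken together with its parameters. We call $x_0+Q_{M'}$ its \emph{window}, and put
\[\vol(E)=\frac{(M'/M)^\kappa}{n^k},\quad z(E)=\frac{nM}{M'},\quad Z(E)=(2z(E))^\tau,\quad \mu_E=\frac{1_E\,\mu}{\vol(E)}.\]
If $n_T$ is coprime to $n$ and $b\in\Omega_T$, then $E_b=\{x\in E:x\equiv b\}$ is a piece with $z(E_b)=z(E)n_T$ and $\mu_{E_b}=|\Omega_T|1_{x\equiv b}\,\mu_E$.

We call $\mu$ \emph{regular} if $M_0^{1/2}\leq M\leq M_0$ and the following hold for all $x$ and for all pieces $E$, of modulus $n$ say, with $z(E)\leq M^{1/2}$:
\begin{itemize}
\item[(R1)] $|Q_M|\,\mu(x)\leq e^{3\Delta}$;
\item[(R2)] $|\mu_E|\leq Z(E)$;
\item[(R3)] $\VE\,\mathcal D_n(\mu_E)\leq|\mu_E|\log\bigl(Z(E)/|\mu_E|\bigr)+Z(E)e^{-\Delta/4}$.
\end{itemize}
The right side of (R3) is homogeneous and concave in the pair $(|\mu_E|,Z(E))$. Hence (R2) and (R3) pass to nonnegative linear combinations of measures $\mu_E$ with the same modulus, when $Z(E)$ is replaced by the corresponding combination.

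\begin{propn}\label{P4}
If $Q_{M_0}$ has a free subset of density at least $e^{-\Delta}$, then there is a regular measure with free support.
\end{propn}

\begin{propn}\label{P5}
No regular measure has free support.
\end{propn}

\subsection{Proof that Propositions \ref{P4} and \ref{P5} imply Theorem \ref{T3}}
Fix $K$. We may assume that $N$ is large, and we take $M_0=\lfloor N^{1/k}\rfloor$. Cover $[1,N]^k$ by at most $2^kN^k/|Q_{M_0}|$ translates of $Q_{M_0}$. The set $B$ has density less than $e^{-\Delta}$ in each of them, and $\Delta\geq c\log N/(\log\log N)^2$.\qed

\section{Setting the stage}

From now on $M_0^{1/2}\leq M\leq M_0$, except while $M$ is being chosen in Section \ref{extremal}. We write $e(t)=e^{2\pi it}$, $\widehat\nu(\alpha)=\sum_x\nu(x)e(-\alpha\cdot x)$ and $|\beta|_*=\max_iM^i|\beta_i|$. The \emph{order} of a rational frequency is its order in $(\mathbb Q/\Z)^k$.

\subsection{Two moment inequalities}

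\begin{lem}\label{moment}
Let $y_1,\dots,y_m$ be independent random variables with finite ranges. Let $F=\sum_{S\subseteq[1,m]}F_S(y_S)$ take values in a real Hilbert space, with $F_S$ of mean zero in each of its variables. Then for $q\geq2$,
\[\E|F|^q\leq\sum_T(3q)^{q|T|}\,\E_{y_T}\Bigl(\sum_{S\supseteq T}(3q)^{|S\setminus T|}\,\E_{y_{S\setminus T}}|F_S|^2\Bigr)^{q/2}.\]
\end{lem}

\begin{proof}
By Taylor's theorem,
\[|a+w|^q\leq|a|^q+q|a|^{q-2}\langle a,w\rangle+\tfrac12q^2(|a|+|w|)^{q-2}|w|^2.\]
Separating the cases $|w|\leq|a|/q$ and $|w|>|a|/q$ shows that $(|a|+|w|)^{q-2}\leq3|a|^{q-2}+(3q|w|)^{q-2}$. So if $a$ is fixed and $\E w=0$, Bernoulli's inequality gives
\[\E|a+w|^q\leq\bigl(|a|^2+3q\,\E|w|^2\bigr)^{q/2}+(3q)^q\,\E|w|^q.\]
Write $F=F'+F''$, where $F''$ collects the terms involving $y_m$, and apply this inequality in the variable $y_m$. The first resulting term is the $q$th power of the norm of $(F',\sqrt{3q}\,F'')$, viewed as a function of $y_1,\dots,y_{m-1}$ whose second component takes values in $L^2(y_m)$. Now use induction on $m$, for this function and for $F''$ with $y_m$ fixed.
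\end{proof}

\begin{lem}\label{transfer}
Let $F$ be a real trigonometric polynomial on $\Z^k$ whose frequencies have order at most $R$ and coprime to $n$. Let $q$ be even, with $R^{q(k+3)}\leq M$. If $\Lambda$ is a product of $k$ progressions of step $n$, each with at least $M^{1/2}$ terms, then the average of $F^q$ over $\Lambda$ is at most $2\|F\|_q^q$, the norm being taken over a full period.
\end{lem}

\begin{proof}
There are at most $R^{k+1}$ frequencies in $F$, so the coefficients of $F^q$ have absolute sum at most $R^{q(k+1)/2}\|F\|_2^q$. Each nonzero frequency of $F^q$ has order at most $R^q$ and coprime to $n$, so its character has average at most $R^qM^{-1/2}$ over $\Lambda$. These frequencies therefore contribute at most $\|F\|_2^q\leq\|F\|_q^q$.
\end{proof}

\subsection{Averages over pieces}
Given $n\geq1$ and $1\leq H\leq2X$, let $M'=\lfloor M/KH\rfloor$. Write $\mathbb A_{n,H}$ for the sum over all pieces with these parameters (all $x_0\in\Z^k$ and all $a$ modulo $n$), each taken with weight $(|Q_M|n^k)^{-1}$. These pieces have $z(E)\leq2KHn$. Those with window inside $Q_M$ have total weight at most $1$. The others whose window meets $Q_M$ have total weight $O(1/K)$. Also $\mathbb A_{n,H}\,\nu(E)/\vol(E)=\nu(\Z^k)$ for every $\nu$. The next lemma is a version of Gallagher's lemma.

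\begin{lem}\label{gall}
For any finitely supported measure $\nu$ with values in a Hilbert space,
\[|Q_M|\sum_{n\zeta=0}\int_{|\beta|_*\leq H}|\widehat\nu(\zeta+\beta)|^2\,d\beta\leq4\,\mathbb A_{n,H}\left|\frac{\nu(E)}{\vol(E)}\right|^2.\]
\end{lem}

\begin{proof}
Let $\omega$ be the uniform probability measure on $Q_{M'}$. By Plancherel's identity in $a$ and in $x_0$, the weighted sum on the right equals $|Q_M|\sum_{n\zeta=0}\int_{\mathbb T^k}|\widehat\nu(\zeta+\beta)|^2|\widehat\omega(\beta)|^2d\beta$. For $|\beta|_*\leq H$ we have $|\widehat\omega(\beta)|\geq1-2\pi k/K\geq1/2$.
\end{proof}

\subsection{Estimates for Weyl sums}
For $\xi$ of order $q$, and $\alpha,\beta\in\mathbb R^k$, put
\[G(\xi)=\frac1q\sum_{d=1}^qe(\xi\cdot\gamma(d)),\quad \mathcal S(\alpha)=\frac1M\sum_{d=1}^Me(\alpha\cdot\gamma(d)),\quad I(\beta)=\int_0^1e(\beta\cdot\gamma(Mt))\,dt.\]
By the Chinese remainder theorem, $G(\xi+\xi')=G(\xi)G(\xi')$ when the two orders are coprime.

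\begin{lem}\label{weyl}
Let $\xi$ have order $q$.
\begin{itemize}
\item[(i)] $|G(\xi)|\leq Cq^{-1/k}$ and $|I(\beta)|\leq C(1+|\beta|_*)^{-1/k}$.
\item[(ii)] $\mathcal S(\xi+\beta)=G(\xi)I(\beta)+O\bigl(q(1+|\beta|_*)/M\bigr)$.
\item[(iii)] Let $0<\eta<1$ and $M\geq\eta^{-C}$. Then $|\mathcal S(\alpha)|\leq C\eta$, unless $\alpha$ has the form $\xi'+\beta$ modulo $\Z^k$ with $\xi'$ of order at most $\eta^{-k}$ and $|\beta|_*\leq\eta^{-k}$.
\item[(iv)] If $q=p^j$ with $j\geq1$ and $p>k$ prime, then $|G(\xi)|\leq kp^{-1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
Parts (i)--(iii) are standard; see \cite[Appendix A]{LM} and \cite[Chapter 7]{V}. Part (iv) for $j=1$ is Weil's bound \cite{W}. For $j\geq2$, averaging over shifts of $d$ by multiples of $p^{j-1}$ removes all $d$ except the roots modulo $p$ of the derivative of $q\xi\cdot\gamma(d)$. There are at most $k-1$ such roots, so $|G(\xi)|\leq(k-1)/p$.
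\end{proof}

\section{The proof of Proposition \ref{P4}}\label{extremal}

Consider all pairs $(M,\nu)$ in which $1\leq M\leq M_0$ and $\nu$ is a probability measure on $Q_M$ with free support. Define
\[\mathcal H(\nu)=\frac1\sigma\log\sum_x\nu(x)\bigl(|Q_M|\nu(x)\bigr)^\sigma\geq0,\qquad \Psi(\nu)=\sum_{p\text{ middle}}\E\,h(\nu_p)\geq0.\]
By compactness we may choose $(M,\mu)$ to maximise
\begin{equation}\label{functional}
\min\{\VE\Psi(\nu),\Delta\}-\mathcal H(\nu)+\sigma\log M.
\end{equation}
Comparison with the uniform measure on the given free set gives
\[\mathcal H(\mu)+\sigma\log(M_0/M)\leq2\Delta.\]
In particular $M\geq M_0^{1/2}$. Write $f=|Q_M|\mu$ and $\phi_p=h'(m_p)$.

\begin{claim}\label{chang}
$\VE\Psi(\mu)\leq\Delta/2$.
\end{claim}

\begin{proof}
Let $J_p=\E(m_p-1)\phi_p$ and $J=\sum_pJ_p$, the sums here being over middle primes. Convexity gives $h(u)\leq(u-1)h'(u)$, so $\Psi(\mu)\leq J$. Let $q$ be the least even integer with $q\geq2\Delta$. It suffices to show $J\leq30q$, so assume $J\geq q$.

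We have $e^{|\phi_p|}-1-|\phi_p|\leq(m_p-1)\phi_p$ pointwise. Indeed, where $m_p\geq1$ the left side is at most $\phi_p(e^{\phi_p}-1)$, and where $m_p\leq1$ it is at most $\phi_p^2$, with $|\phi_p|\leq1-m_p$. Hence $\E e^{t\phi_p}\leq1+t\,\E\phi_p+t^2J_p$ for $|t|\leq1$. By independence, $\Xi=\sum_p(\phi_p-\E\phi_p)$ satisfies $\E e^{t\Xi}\leq e^{t^2J}$. Take $t=\sqrt{q/J}$ and use $\Xi^q\leq(q/et)^q(e^{t\Xi}+e^{-t\Xi})$ to get $\|\Xi\|_q^q\leq2(qJ)^{q/2}$.

Lemma \ref{transfer} applies with $R=p_2^{2k}$, because $qs=o(L)$. So the average of $\Xi^q$ over $Q_M$ is at most $4(qJ)^{q/2}$. Since $1/(q-1)\leq\sigma$, the normalised $L^{q/(q-1)}(Q_M)$ norm of $f$ is at most $e^{\mathcal H(\mu)/q}\leq e$. H\"older's inequality now gives $J=\int\Xi\,d\mu\leq2e\sqrt{qJ}$, whence $J\leq30q$.
\end{proof}

By Claim \ref{chang} the minimum in \eqref{functional} equals $\VE\Psi$ near $\mu$. Put $\rho=f^\sigma e^{-\sigma\mathcal H(\mu)}$, so that $\int\rho\,d\mu=1$. Differentiating \eqref{functional} along measures with the same support as $\mu$, we find that on this support
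\begin{equation}\label{stationary}
\VE\sum_{p\text{ middle}}\Bigl(\phi_p(x)-\int\phi_p\,d\mu\Bigr)=\Bigl(1+\frac1\sigma\Bigr)(\rho(x)-1).
\end{equation}
It follows that $\rho\leq p_2^2$, and so $\log f\leq\mathcal H(\mu)+2\sigma^{-1}\log p_2\leq3\Delta$. This is (R1).

Now let $E$ be a piece with modulus $n$ and $z=z(E)\leq M^{1/2}$. Split it into $n^{\kappa-k}$ parts by fixing $x_i$ modulo $n^i$ for each $i$. For a part $E'$ put $\mu_{E'}=(nM/M')^\kappa1_{E'}\mu$. Then $\mu_E$ is the average of the $\mu_{E'}$, so it suffices to prove (R2) and (R3) for each $\mu_{E'}$, with the same value $Z(E)$. Suppose that $Y=|\mu_{E'}|>0$, and put $\nu=\mu_{E'}/Y$ and $\bar\rho=\int\rho\,d\nu$.

The set $E'$ lies in a translate of $\{(ny_1,\dots,n^ky_k):y\in Q_{M''}\}$, where $M''=\lceil M'/n\rceil$. In the coordinates $y$, the measure $\nu$ becomes a measure $\nu'$ on $Q_{M''}$. Its support is free, since a difference $\gamma(d)$ in $y$ is a difference $\gamma(nd)$ in $x$. Moreover
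\[\mathcal H(\nu')-\mathcal H(\mu)=\frac{\log\bar\rho}\sigma-\log Y+\kappa\log\frac{nM''}{M'},\]
and the last term is at most $\kappa M^{-1/2}\leq\sigma$. The maximality of $(M,\mu)$ therefore gives
\begin{equation}\label{compare}
\min\{\VE\Psi(\nu'),\Delta\}-\VE\Psi(\mu)-\frac{\log\bar\rho}\sigma+\log Y\leq\sigma\log z+\sigma.
\end{equation}
If $\VE\Psi(\nu')>\Delta$, then Claim \ref{chang} and the bound $\bar\rho\leq p_2^2$ yield
\begin{equation}\label{caseB}
\log Y\leq\sigma\log z-\Delta/3.
\end{equation}

Suppose instead that $\VE\Psi(\nu')\leq\Delta$. For $p\nmid n$ the function $\nu'_p$ is a rearrangement of $\nu_p$. Discard the terms of $\Psi(\nu')$ with $p\mid n$, and use \eqref{stationary} together with $h(m_p)\leq(m_p-1)\phi_p$. This gives
\[\VE\Psi(\nu')-\VE\Psi(\mu)\geq\VE\mathcal D_n(\nu)+\Bigl(1+\frac1\sigma\Bigr)(\bar\rho-1)-\VE\sum_{p\mid n}\E(\nu_p-1)\phi_p,\]
where the sum is over middle primes. Let $\bar m_p=\max m_p\geq1$. Then $\phi_p\leq\log\bar m_p$. Also $-\phi_p\leq\min\{(1-m_p)_+,\log2\}$, so $-\E\phi_p\leq\min\{\bar m_p-1,\log2\}\leq2\log\bar m_p$. Thus each term of the sum is at most $3\log\bar m_p$. Furthermore
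\[\Bigl(1+\frac1\sigma\Bigr)(\bar\rho-1)-\frac{\log\bar\rho}\sigma\geq\frac{\log(1+\sigma)-\sigma}\sigma\geq-\sigma,\]
the left side being smallest at $\bar\rho=1/(1+\sigma)$. Hence \eqref{compare} becomes
\begin{equation}\label{caseA}
\log Y+\VE\mathcal D_n(\nu)\leq\sigma\log z+2\sigma+3\VE\sum_{p\mid n}\log\bar m_p.
\end{equation}

In both cases $\log Y$ is at most the right side of \eqref{caseA}. Apply this to the pieces with window $Q_M$ and modulus $n_p$, for which $|\mu_E|$ runs through the values of $m_p$. We get $(1-3\VE)\log\bar m_p\leq2k\sigma\log p+2\sigma$, and so $\log\bar m_p\leq3k\sigma\log p$. For a general piece, the right side of \eqref{caseA} is therefore at most $\log Z(E)$. This proves (R2), and it proves (R3) whenever \eqref{caseA} holds. If \eqref{caseB} holds, then (R3) follows from $\mathcal D_n(\mu_{E'})\leq p_2^2Y\leq Z(E)e^{-\Delta/4}$.\qed

\section{The proof of Proposition \ref{P5}}

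Let $\mu$ be a regular measure on $Q_M$. By (R2), for middle $p$ we have
\begin{equation}\label{marg}
0\leq m_p\leq2,\qquad\|m_p-1\|_2^2\leq\max m_p-1\leq C\sigma\log p.
\end{equation}
For $p>p_1$ and $b\in\Omega_p$ put
\[\chi_p(x,b)=|\Omega_p|1_{x\equiv b}-m_p(b),\qquad t_p=Kp^{-1/2}n_p^{1/s}.\]
For a piece $E$ with modulus $n$ and $z(E)\leq X^4$, define
\[\mu_E^S(b)=\int\chi_S(x,b)\,d\mu_E(x)\quad(b\in\Omega_S),\qquad \mathcal W(E)^2=\sum_St_S\|\mu_E^S\|_2^2.\]
The sum is over all $S$, including $\emptyset$, with $(n_S,n)=1$ and $z(E)n_S\leq X^4$. Each $\mu_E^S$ has mean zero in each of its variables. Our first lemma says that, once its marginals are subtracted, $\mu$ has only weak correlations between different primes.

\begin{lem}\label{energy}
$\mathcal W(E)\leq CZ(E)^2$ for every piece with $z(E)\leq X^4$.
\end{lem}

The second lemma puts this into the form needed in the circle method. Let $W=\prod_{p\leq p_1}p^{2k}$, and note that $\sigma\log W\leq C/K$. Call $r\geq1$ \emph{deep} if every prime dividing $r$ does so to a power greater than $2k$. With $\omega(r)$ the number of prime factors, an Euler product shows that
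\begin{equation}\label{deep}
\sum_{r\text{ deep}}8^{\omega(r)}r^{-2/(3k)}\leq C.
\end{equation}
For deep $r$, let $\mathcal Z_r$ be the set of frequencies of order $rr'$ with $r'\mid W$ and $(r,r')=1$. Put
\[\mathcal K_r(x,y)=|Q_M|\sum_{\zeta\in\mathcal Z_r}G(\zeta)\int_{|\beta|_*\leq X}I(\beta)\,e\bigl((\zeta+\beta)\cdot(x-y)\bigr)\,d\beta.\]
A real kernel $\mathsf N$ on $\Omega_p\times\Omega_p$ acts by $\mathsf Nf(x)=\E_y\mathsf N(x,y)f(y)$. We write $\|\mathsf N\|$ for its operator norm on $L^2$. Products of kernels are always pointwise.

\begin{lem}\label{sum}
For each $p>p_1$, let $\mathcal N_p$ be a list of at most seven kernels, each satisfying
\[\|\mathsf N\|\leq Cp^{-1/2},\qquad\|\mathsf Nm_p\|_1+\|\mathsf N^*m_p\|_1\leq\delta_p,\]
where $\delta_p=0$ for large $p$. For deep $r$, and $U$ with $(n_U,r)=1$ and $rn_U\leq X^2$, put
\[\mathcal I(r,U)=\sum_{(\mathsf N_p)\in\mathcal N_U}\sup_{a,a'}\left|\iint a(x)a'(y)\,\mathcal K_r(x,y)\,\mathsf N_U(x,y)\,d\mu(x)\,d\mu(y)\right|,\]
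where $a,a'$ run over real functions that are bounded by $1$ and periodic modulo $r$. Then $\mathcal I(r,\emptyset)\leq Cr^{-3/(4k)}$ and
\[\sum_{U\neq\emptyset}n_U^{1/s}\,\mathcal I(r,U)\leq Cr^{-3/(4k)}\Bigl(K^{-1}+\exp\Bigl(C\sum_p\delta_p\Bigr)-1\Bigr).\]
\end{lem}

We now assume that the support of $\mu$ is free and derive a contradiction from Lemma \ref{sum}. The two lemmas are proved afterwards.

\subsection{Reweighting the curve}
For $p>p_1$ let
\[R_p(x,y)=\sum_{n_p\xi=0,\ \xi\neq0}G(\xi)\,e(\xi\cdot(x-y)).\]
Then $1+R_p(x,y)$ is $|\Omega_p|$ times the proportion of $d$ with $y-x\equiv\gamma(d)\bmod n_p$. In particular it is nonnegative. Both $R_p$ and $R_p^*$ annihilate constants, and $\|R_p\|\leq kp^{-1/2}$ by Lemma \ref{weyl}(iv). Put
\[\phi=R_pm_p,\quad\psi=R_p^*m_p,\quad c_p=\langle m_p,\phi\rangle=\langle m_p,\psi\rangle,\quad g_p=-\phi,\quad g_p'=c_p-\psi.\]
By \eqref{marg}, $|\phi|$, $|\psi|$ and $|c_p|$ are at most $1$, and their $L^2$ norms are at most $Cp^{-1/2}\|m_p-1\|_2$. For large $p$ they all vanish. Define
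\[\mathsf M_p(x,y)=(1+g_p(x))(1+R_p(x,y))(1+g_p'(y))-1.\]
This is the sum of the seven nonempty products of $g_p(x)$, $R_p(x,y)$ and $g_p'(y)$. Each of these has operator norm at most $Cp^{-1/2}$. Direct computation gives
\begin{align*}
\mathsf M_pm_p&=-\phi^2+(1-\phi)\bigl(c_p\phi-R_p(\psi m_p)\bigr),\\
\mathsf M_p^*m_p&=-(\psi-c_p)^2-(1-\psi+c_p)R_p^*(\phi m_p).
\end{align*}
Every term here is of second order, so for middle $p$
\begin{equation}\label{defect}
\|\mathsf M_pm_p\|_1+\|\mathsf M_p^*m_p\|_1\leq Cp^{-1}\sqrt{\sigma\log p}.
\end{equation}
The sum of the right side over middle $p$ is $O(\sqrt{\sigma s})=o(1)$.

\subsection{The circle method}
Let $X_0=X^{1/(8k^2)}$. Put $g=\sum_Tg_T$ and $g'=\sum_Tg'_T$, both sums being over sets of middle primes with $n_T\leq X_0$. Then $|g|,|g'|\leq X_0$. Since the support of $\mu$ is free,
\begin{equation}\label{zero}
0=\frac{|Q_M|}M\sum_{d=1}^M\sum_x(g\mu)(x)\,(g'\mu)(x+\gamma(d))=|Q_M|\int_{\mathbb T^k}\overline{\widehat{g\mu}}\;\widehat{g'\mu}\;\mathcal S\,d\alpha.
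\end{equation}
Every rational frequency can be written uniquely as $\xi=\zeta+\sum_{p\in S}\xi_p$, where $\zeta\in\mathcal Z_r$ for some deep $r$, $(n_S,r)=1$, and $n_p\xi_p=0\neq\xi_p$. As major boxes we take the sets $\{\xi+\beta:|\beta|_*\leq X\}$ with $rn_S\leq X$. These $\xi$ have order at most $WX=M^{o(1)}$, so the boxes are disjoint. They include every $\xi$ of order at most $X^{1/(2k)}$.

Apply Lemma \ref{weyl}(ii) on the boxes, and Lemma \ref{weyl}(iii) with $\eta=X^{-1/(2k^2)}$ off them. By Plancherel's identity and (R1), the total error in \eqref{zero} is $O(\eta X_0^2e^{3\Delta})=o(1)$. Thus
\begin{equation}\label{expanded}
\sum_{rn_S\leq X}\ \sum_{n_T,n_{T'}\leq X_0}\iint g_T(x)\,g'_{T'}(y)\,\mathcal K_r(x,y)\,R_S(x,y)\,d\mu(x)\,d\mu(y)=o(1).
\end{equation}

To each term attach the set $U$ of primes in $S\cup T\cup T'$ that do not divide $r$, and call $rn_U$ the \emph{height} of the term. All heights are at most $X^2$. To bound the terms of height greater than $X_0$, use Lemma \ref{sum} with $\mathcal N_p$ the list of seven products, and $\delta_p=Cp^{-1/2}$ for middle $p$. The primes dividing $r$ give at most $4^{\omega(r)}$ choices of weights, each bounded by $2^{\omega(r)}$. By \eqref{deep}, these terms contribute at most
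\[X_0^{-1/s}\sum_r8^{\omega(r)}r^{1/s}\sum_Un_U^{1/s}\mathcal I(r,U)\leq C\exp\bigl(-cLs^{-9/4}+CLs^{-5/2}\bigr)=o(1).\]
Here we used $\sum_{p\leq p_2}p^{-1/2}\leq C\sqrt{p_2}/s$.

Since $n_S$, $n_T$ and $n_{T'}$ all divide $rn_U$, every choice of $(r,S,T,T')$ of height at most $X_0$ occurs in \eqref{expanded}. Summing these terms, we obtain
\[\sum_{rn_U\leq X_0}\iint\prod_{p\mid r,\ p>p_1}(1+g_p(x))(1+g_p'(y))\;\mathcal K_r(x,y)\,\mathsf M_U(x,y)\,d\mu(x)\,d\mu(y)=o(1).\]
Apply Lemma \ref{sum} again, now with $\mathcal N_p=\{\mathsf M_p\}$ and with $\delta_p$ given by \eqref{defect}. The terms with $U\neq\emptyset$ contribute $O(1/K)+o(1)$. The terms with $U=\emptyset$ in which $r$ has a prime factor exceeding $p_1$ are bounded by a tail of \eqref{deep}, so they contribute $o(1)$. Hence
\begin{equation}\label{small}
\Phi(\mu)=O(1/K),\qquad\text{where}\quad\Phi(\nu)=|Q_M|\sum_\zeta G(\zeta)\int_{|\beta|_*\leq X}I(\beta)|\widehat\nu(\zeta+\beta)|^2d\beta.
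\end{equation}
In this sum $\zeta$ runs over the sets $\mathcal Z_r$ with $r\leq X_0$ composed of primes up to $p_1$.

\subsection{The main term}\label{main}
Let $\upsilon$ be the uniform probability measure on $Q_M$. The function $|Q_M||\widehat\upsilon|^2$ has integral $1$, and all but $O(1/X)$ of this comes from $|\beta|_*\leq X$. By Lemma \ref{weyl}(ii) and the identity in \eqref{zero},
\[\Phi(\upsilon)=\frac1M\sum_{d=1}^M\prod_{i=1}^k\Bigl(1-\frac{d^i}{M^i}\Bigr)+o(1),\]
so $|\Phi(\upsilon)|\geq2^{-k-2}$. Letting $H$ run over the powers of $2$ up to $2X$, Lemma \ref{weyl}(i) gives
\begin{equation}\label{dyadic}
|G(\zeta)I(\beta)|\leq Cr^{-1/k}\sum_HH^{-1/k}1_{|\beta|_*\leq H}\qquad(\zeta\in\mathcal Z_r,\ |\beta|_*\leq X).
\end{equation}
By Cauchy--Schwarz and Lemma \ref{gall}, we have $|\Phi(\mu)-\Phi(\upsilon)|\leq2\sqrt{\mathcal E}+\mathcal E$, where
\[\mathcal E=C\sum_{r}\sum_H(rH)^{-1/k}\,\mathbb A_{Wr,H}\bigl(|\mu_E|-|\upsilon_E|\bigr)^2\]
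and $r$ has the same range as in \eqref{small}.

Fix $r$ and $H$, and let $Z$ be the common value of $Z(E)$. The difference $|\mu_E|-|\upsilon_E|$ has weighted sum zero, and is at most $2Z$ in absolute value by (R2). It is at most $Z-1+O(M^{-1/2})$ when the window lies inside $Q_M$, and the other relevant windows have weight $O(1/K)$. Therefore
\[\mathbb A_{Wr,H}\bigl(|\mu_E|-|\upsilon_E|\bigr)^2\leq4Z\,\mathbb A_{Wr,H}\bigl(|\mu_E|-|\upsilon_E|\bigr)_+\leq CZ\Bigl(Z-1+\frac ZK\Bigr).\]
Since $\log Z\leq C/K+\tau\log(rH)$, this is at most $CK^{-1}(rH)^{1/(4k)}$. By \eqref{deep} we get $\mathcal E=O(1/K)$. Hence $|\Phi(\mu)|\geq2^{-k-2}-O(K^{-1/2})$, which contradicts \eqref{small} when $K$ is large. This proves Proposition \ref{P5}, given the two lemmas.\qed

\subsection{Proof of Lemma \ref{energy}}\label{energyproof}
Let $\mathcal M$ be the maximum of $\mathcal W(E)/Z(E)^2$ over pieces with $z(E)\leq X^4$. It is finite, because only finitely many of these pieces meet $Q_M$. We will show that $\mathcal M^2\leq C\mathcal M+1$. Fix such a piece $E$, with modulus $n$, and write $Z=Z(E)$. In this proof we consider only primes that do not divide $n$.

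We first observe a random sample of the middle primes. For middle $p$ put
\[\theta_p=200st_p\leq400Ksp^{-1/2}\leq1/2.\]
Let the variables $y_p$ be independent, with $y_p$ equal to a symbol $*$ with probability $1-\theta_p$, and otherwise uniform on $\Omega_p$. Functions on $\Omega_p$ are given the value $0$ at $*$. Put $V=\{p:y_p\neq*\}$ and
\[\omega_y(x)=\prod_{p\in V}\bigl(1+\tfrac14\chi_p(x,y_p)\bigr),\qquad\nu_y=\omega_y\mu_E,\qquad Y(y)=|\nu_y|.\]
Then $0\leq\omega_y\leq|\Omega_V|$, and for each $x$ the average of $\omega_y(x)$ over $y$ with $V$ fixed is $1$. Let $\bar\omega_y$ be the mean of $\omega_y$ over $\Omega_V$.

Call $y$ \emph{typical} if $n_V\leq M^{1/4}$, and set $\lambda=4/s$. We have $\sum_p\theta_p=O(K\sqrt{p_2})=o(L/s)$. So by \eqref{sizes},
\begin{equation}\label{tail}
\E_y\bigl[|\Omega_V|^\lambda1_{y\text{ not typical}}\bigr]\leq M^{-1/(4s)}\,\E_y\bigl[|\Omega_V|^\lambda n_V^{1/s}\bigr]\leq M^{-1/(5s)}.
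\end{equation}
This is $o(X^{-C})$ for every fixed $C$.

\begin{claim}\label{sample}
$\E_yY^{1+\lambda}\leq CZ^2$.
\end{claim}

\begin{proof}
We raise the probabilities $\theta_p$ from $0$ to their final values, one dyadic block at a time and in increasing order. Consider the block $(P,2P]$, where $P=2^ip_1$. Let $\varphi(u)$, for $0\leq u\leq1$, be the value of $\E_yY^{1+\lambda}$ when the probabilities are $\theta_p$ below the block, $u\theta_p$ within it, and $0$ above it. The bound \eqref{tail} remains valid for these smaller probabilities.

If $y_p=*$ and $Y(y)>0$, then changing $y_p$ to $b$ multiplies $Y$ by $1+w$, where $w=(v-m_p(b))/4$ and $v=(\nu_y)_p(b)/Y$. The mean of $w$ over $b$ is zero. Moreover
\[(1+w)^{1+\lambda}-1-(1+\lambda)w\leq C\lambda D(v,m_p(b)).\]
Indeed, as functions of $v\in[0,|\Omega_p|]$ both sides vanish to second order at $m_p(b)$. The second derivatives compare because $h''(v)=1/(1+v)$, $(1+v)/4\leq1+w\leq|\Omega_p|$ and $|\Omega_p|^\lambda\leq e^2$. Now $\E_yY^{1+\lambda}$ is affine in each probability, and the event $y_p=*$ has probability at least $1/2$. Hence
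\begin{equation}\label{russo}
\varphi'(u)\leq C\lambda KsP^{-1/2}\,\E_y\bigl[Y^\lambda\mathcal D_{nn_V}(\nu_y)\bigr].
\end{equation}

For any $y$ we have $Y^\lambda\mathcal D_{nn_V}(\nu_y)\leq p_2^2(Z|\Omega_V|)^\lambda Y$, and the average of $Y$ with $V$ fixed is $|\mu_E|\leq Z\leq X$. So by \eqref{tail}, the $y$ that are not typical contribute $o(1)$ to the expectation in \eqref{russo}.

For typical $y$ we use the identity $\nu_y=\E_{b\in\Omega_V}\omega_y(b)\mu_{E_b}$. Put $Z_y=\bar\omega_yZn_V^\tau$. Then (R2) and (R3) give $Y\leq Z_y$ and
\[\VE Y^\lambda\mathcal D_{nn_V}(\nu_y)\leq Y^{1+\lambda}\log\frac{Z_y^{1+\lambda}}{Y^{1+\lambda}}+Z_y^{1+\lambda}e^{-\Delta/4}.\]
Let $\Theta=\log\E_yZ_y^{1+\lambda}\geq0$. Since $\bar\omega_y=\prod_{p\in V}\bigl(1+\frac14(1-m_p(y_p))\bigr)$, independence and \eqref{marg} give
\[\Theta\leq2\log Z+C\sigma\sum_{p\leq2P}\theta_p\log p\leq2\log Z+C\sigma Ks\sqrt P=o(\Delta).\]
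Let $\varphi_0\leq\varphi$ be the contribution of the typical $y$ to $\varphi$. By Jensen's inequality, the logarithmic term above has expectation over typical $y$ at most $\varphi_0\log(e^\Theta/\varphi_0)\leq\varphi\Theta+1$. The last term has expectation $o(1)$. Thus \eqref{russo} gives
\[\frac d{du}\log(1+\varphi)\leq C\lambda\bigl(KsP^{-1/2}(1+\log Z)+\sigma K^2s^2\bigr).\]
There are $O(s)$ blocks, $Ksp_1^{-1/2}\leq1$ and $\sigma K^2s^2\leq1$. So in total $\log(1+\varphi)$ increases by at most $C+C\lambda\log Z$. Its initial value is at most $\log(1+Z^{1+\lambda})$, and the claim follows.
\end{proof}

Next we express $\mathcal W(E)^2$ in terms of the sample. For middle $p$ put $w_p=4t_p/\theta_p=1/(50s)$. For large $p$ put $w_p=t_p$ and $\theta_p=1$, and let $y_p$ be the residue of $x$ in $\Omega_p$. We continue to write $y$ for the middle coordinates alone. Define
\[F(y,x)=\sum_Sw_S\,\mu_E^S\bigl((y_p)_{p\in S}\bigr),\]
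summed over the sets $S$ that occur in $\mathcal W(E)$. Let $\psi$ have mean zero on $\Omega_p$. Then $\langle\psi,\chi_p(x,\cdot)\rangle$ equals $(4/\theta_p)\,\E_{y_p}[(1+\frac14\chi_p(x,y_p))\psi(y_p)]$ if $p$ is middle, and it equals $\psi(x)$ if $p$ is large. Therefore
\begin{equation}\label{dual}
\mathcal W(E)^2=\int\sum_St_S\langle\mu_E^S,\chi_S(x,\cdot)\rangle\,d\mu_E(x)=\E_y\int F(y,x)\,d\nu_y(x).
\end{equation}
Trivially $|F|\leq X^C$, so by \eqref{tail} the $y$ that are not typical contribute $o(1)$.

Let $S'$ be the set of large primes in $S$. For $j\geq0$, let $F_j$ be the part of $F$ coming from those $S$ with
\[2^j-1\leq s^{-1}\log n_{S'}<2^{j+1}-1.\]
Only $j$ with $2^js\leq5\log X$ occur. Let $q_j$ be the largest even integer not exceeding $\min\{\Delta,\ \log M/((2k+6)2^js)\}$. Then
\[s\leq q_j\leq\Delta,\qquad 3\Delta/q_j\leq C+C\sigma s2^j\leq C+2^{j-1}.\]
Let $\Gamma_j(y)$ be the $L^{q_j}$ norm of the periodic function $F_j(y,\cdot)$.

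\begin{claim}\label{nested}
$(\E_y\Gamma_j^s)^{1/s}\leq Ce^{-2^j}\mathcal MZ^2$.
\end{claim}

\begin{proof}
Put $A_p=3s$ for middle $p$, and $A_p=3q_j$ for large $p$. Fix $y$ and apply Lemma \ref{moment} with exponent $q_j$ in the large primes. Replace each average over $\Omega_T$ by a sum, and use that the $\ell^{q_j}$ norm is at most the $\ell^s$ norm. This bounds $\Gamma_j(y)^s$ by a sum of $s$th powers of norms of Hilbert space valued functions of $y$. Apply Lemma \ref{moment} with exponent $s$ to each of these functions. The result is
\[\E_y\Gamma_j^s\leq\sum_T\sum_{b\in\Omega_T}\Bigl(A_T^2\sum_{S\supseteq T}A_{S\setminus T}\,\theta_{S\setminus T}\,w_S^2\,\|\mu_E^S(b,\cdot)\|_2^2\Bigr)^{s/2},\]
where $S$ is restricted to the sets that occur in $F_j$. For these sets $w_S\leq e^{1-2^j}\tilde w_S$, where $\tilde w_p=w_p$ for middle $p$ and $\tilde w_p=w_pn_p^{1/s}$ for large $p$. We have
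\begin{equation}\label{numerics}
A_p\theta_p\tilde w_p^2\leq t_p,\qquad3A_p\tilde w_pn_p^{2\tau}\leq\rho_p:=e^{-1}\min\{1,p_2/p\}^{1/3}.
\end{equation}
For middle $p$, the two left sides are $0.24\,t_p$ and $0.18+o(1)$. For large $p$, both inequalities follow from
\[9K\Delta p^{-1/2}n_p^{3/s}\leq CK\Delta p_2^{-1/2}(p_2/p)^{1/3}\leq Cs^{-1/2}(p_2/p)^{1/3}.\]

By \eqref{marg}, the measure $\chi_T(\cdot,b)\mu_E$ is a linear combination of the measures $\mu_{E_{b'}}$, $b'\in\Omega_T$, with coefficients of absolute sum at most $3^{|T|}$. The condition $z(E)n_S\leq X^4$ is the same as $z(E_{b'})n_{S\setminus T}\leq X^4$. So the triangle inequality gives
\[\Bigl(\sum_{S\supseteq T}t_{S\setminus T}\|\mu_E^S(b,\cdot)\|_2^2\Bigr)^{1/2}\leq3^{|T|}\max_{b'}\mathcal W(E_{b'})\leq3^{|T|}\mathcal MZ^2n_T^{2\tau}.\]
Combining this with \eqref{numerics}, we get
\[\E_y\Gamma_j^s\leq\bigl(e^{1-2^j}\mathcal MZ^2\bigr)^s\prod_p\bigl(1+|\Omega_p|\rho_p^s\bigr).\]
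The product is bounded, since $\sum_p|\Omega_p|\rho_p^s\leq Ce^{-s}p_2^{2k^2+1}\leq C$.
\end{proof}

Write $q=q_j$ and $q'=q/(q-1)$, and let $y$ be typical. Split $E$ into residue classes modulo $nn_V$. On each class $\omega_y$ is constant. Each class is a product of progressions with at least $M^{1/2}$ terms, and has at most $2^k|Q_M|\vol(E)/|\Omega_V|$ points. The frequencies of $F_j(y,\cdot)$ have order at most $\exp(2^{j+1}s)$ and coprime to $nn_V$. So Lemma \ref{transfer} and (R1) give
\[\int F_j(y,x)^q\,d\nu_y(x)\leq Ce^{3\Delta}\,\bar\omega_y\,\Gamma_j(y)^q.\]
Where $\Gamma_j\neq0$, write $F_j=\Gamma_j\cdot(F_j/\Gamma_j)$. Apply H\"older's inequality twice, using $\E_y\bar\omega_y=1$ and $q'(1+\lambda)/\lambda\leq s$:
\begin{align*}
\E_y1_{y\text{ typical}}\int|F_j|\,d\nu_y&\leq Ce^{3\Delta/q}\bigl(\E_yY\Gamma_j^{q'}\bigr)^{1/q'}\\
&\leq Ce^{3\Delta/q}\bigl(1+\E_yY^{1+\lambda}\bigr)\bigl(\E_y\Gamma_j^s\bigr)^{1/s}.
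\end{align*}
By Claims \ref{sample} and \ref{nested}, this is at most $Ce^{-2^{j-1}}\mathcal MZ^4$. Summing over $j$ in \eqref{dual} gives $\mathcal W(E)^2\leq C\mathcal MZ^4+1$. Hence $\mathcal M^2\leq C\mathcal M+1$, and so $\mathcal M\leq C$.\qed

\subsection{Proof of Lemma \ref{sum}}
Every $\mathsf N\in\mathcal N_p$ can be written as
\[\mathsf N(x,y)=\langle\chi_p(x,\cdot),\mathsf N\chi_p(y,\cdot)\rangle+f(x)+f'(y),\]
where $f=\mathsf Nm_p-\langle m_p,\mathsf Nm_p\rangle$ and $f'=\mathsf N^*m_p$. Here $\|f\|_1+\|f'\|_1\leq3\delta_p$. Expanding $\mathsf N_U$ accordingly splits $U$ into disjoint sets $S$, $T$ and $T'$, on which the first, second and third summand is chosen. Only middle primes occur in $T\cup T'$. Write
\[f_T\,\mu=\E_{b\in\Omega_T}f_T(b)\,\mu^{(b)},\qquad\mu^{(b)}=|\Omega_T|1_{x\equiv b}\,\mu,\]
and do the same for $T'$.

Fix $T,T',b,b'$. We must bound the integral of $a(x)a'(y)\mathcal K_r(x,y)\prod_{p\in S}\langle\chi_p(x,\cdot),\mathsf N_p\chi_p(y,\cdot)\rangle$ against $d\mu^{(b)}(x)\,d\mu^{(b')}(y)$. Insert the definition of $\mathcal K_r$, and use \eqref{dyadic} and Cauchy--Schwarz. Then apply Lemma \ref{gall}, with modulus $Wr$, to the $L^2(\Omega_S)$-valued measure $a(x)\chi_S(x,\cdot)\mu^{(b)}(x)$ and to its counterpart for $b'$. As $a$ and $a'$ are constant on each piece, the integral is at most
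\[Cr^{-1/k}\prod_{p\in S}\|\mathsf N_p\|\sum_HH^{-1/k}\Bigl(\mathbb A_{Wr,H}\|\mu^S_{E_b}\|_2^2\Bigr)^{1/2}\Bigl(\mathbb A_{Wr,H}\|\mu^S_{E_{b'}}\|_2^2\Bigr)^{1/2},\]
uniformly in $a$ and $a'$.

Multiply by $n_S^{1/s}$ and sum over the at most $7^{|S|}$ choices of kernels. This replaces the product of norms by at most $(C/K)^{|S|}t_S$. For the sets $S$ in question we have $z(E_b)n_S\leq2KHWrn_U\leq X^4$. So Lemma \ref{energy} and the bound $(KW)^\tau\leq C$ give
\[\sum_St_S\,\mathbb A_{Wr,H}\|\mu^S_{E_b}\|_2^2\leq C(Hrn_T)^{4\tau},\]
and likewise for $b'$. By Cauchy--Schwarz, the sum over $S$ and $H$ is at most $Cr^{-3/(4k)}(n_Tn_{T'})^{2\tau}$. There is an additional factor $C/K$ if $S=\emptyset$ is omitted.

Taking $T=T'=\emptyset$ gives the bound for $\mathcal I(r,\emptyset)$ and the term $K^{-1}$ in the lemma. For the remaining pairs $(T,T')$, average over $b$ and $b'$ and sum over the choices of kernels on $T\cup T'$. Since $n_p^{1/s+2\tau}\leq4$ for middle $p$, these pairs contribute at most $Cr^{-3/(4k)}\bigl(\prod_p(1+C\delta_p)-1\bigr)$.\qed

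\end{document}
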